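\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage{typearea}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\IC}{{\bf C}}
\newcommand{\IR}{{\bf R}}
\newcommand{\IQ}{{\bf Q}}
\newcommand{\IZ}{{\bf Z}}
\newcommand{\IN}{{\bf N}}
\newcommand{\IQbar}{\overline{\bf Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\td}{{\rm td}}
\newcommand{\Lie}{{\rm Lie}\,}
\newcommand{\End}{{\rm End}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\spc}[1]{\langle #1\rangle}

\begin{document}
\title[Complex multiplication and linear relations]{Complex multiplication and linear relations: the Zilber--Pink conjecture for $Y(1)\times A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two properties of a point $(s,x)$ of $\cA_g\times A$, where $\cA_g$ is the Siegel modular variety and $A$ is an abelian variety over the algebraic numbers: $s$ has complex multiplication, and $x$ satisfies linear relations. Taken separately they are the subject of the Andr\'e--Oort theorem and of the recent Zilber--Pink theorem for abelian varieties. We prove the common generalization of these two theorems, for subvarieties of any dimension. In particular the full Zilber--Pink conjecture holds for the product of a modular or Shimura curve with $A$.
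\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over $\IQbar\subset\IC$ and let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. Thus $\cA_1=Y(1)$ is the $j$-line.

Two properties of a point $(s,x)$ of $\cA_g\times A$ will concern us. The first is that $s$ is special, that is, the corresponding abelian variety has complex multiplication. The second is that $x$ lies in an algebraic subgroup of $A$ of given codimension.

Habegger, Jones and Masser \cite{HJM} attached four properties of this sort to a single parameter $t$. Two were about complex multiplication and two were about torsion, and they bounded effectively the $t$ having any two of them. Behind their six problems stands the conjecture of Zilber \cite{Zilber} and Pink \cite{Pink}. It allows any number of parameters, and it allows linear relations in place of torsion.

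In our setting it reads as follows. A \emph{torsion coset} is a translate of an abelian subvariety of $A$ by a torsion point. A \emph{special subvariety} of $\cA_g\times A$ is the product of a special subvariety of $\cA_g$ and a torsion coset. An irreducible closed subvariety $V$ lies in a smallest special subvariety $\spc V$. If $T\subset\spc V$ is special, then a component $W$ of $V\cap T$ is called \emph{atypical} if
\begin{equation}\label{eq:atypical}
\dim W>\dim V+\dim T-\dim\spc V .
\end{equation}
The conjecture asserts that $V$ has only finitely many maximal atypical subvarieties.

Each of our two properties is now understood on its own.

For the first this is the Andr\'e--Oort conjecture. It was proved by Andr\'e \cite{Andre} for $Y(1)^2$, by Pila \cite{Pila11} for $Y(1)^n$, and by Tsimerman \cite{Tsimerman} for $\cA_g$.

For the second it is the Zilber--Pink conjecture for $A$. Habegger and Pila \cite{HP} proved it for curves over $\IQbar$, and a preprint of OpenAI \cite{OAI} proves it for all subvarieties over $\IQbar$. Barroero and Dill \cite{BD} had shown how to pass from $\IQbar$ to $\IC$.

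Much less was known about the two properties together. If $x$ is required to be torsion, then there are the results of Andr\'e--Oort--Manin--Mumford type beginning with Pila \cite{Pila09,Pila11}. Linear relations appear in the work of Rosen and Silverman \cite{RS}, Buium and Poonen \cite{BP}, and K\"uhne \cite{Kuehne} on the independence of Heegner points. The closest result that we know is that of Pila and Tsimerman \cite{PT22}. It treats powers of a correspondence between a modular or Shimura curve and an elliptic curve, so that $x$ is an algebraic function of $s$. In neighbouring ambient spaces there are theorems for curves, such as those of Barroero \cite{Barroero} in fibre powers of the Legendre family and of Papas \cite{Papas} in $Y(1)^3$.

Here we deal with every $V$.

In Theorem \ref{thm:points} we take a family of subvarieties of dimension $w$ in $A$, parametrized by a special subvariety of $\cA_g$ and not contained in a proper algebraic subgroup. We show that the $(s,x)$ with $s$ special and $x$ in a subgroup of codimension greater than $w$ are not Zariski dense in the total space.

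In Theorem \ref{thm:atypical} we deduce that for any complex $V\subset\cA_g\times A$ the atypical subvarieties lying over special points of $\cA_g$ are not Zariski dense in $V$. For $A=0$ this is the Andr\'e--Oort theorem, and for $V$ inside one special fibre it is the Zilber--Pink theorem for $A$.

In Theorem \ref{thm:zp} we obtain the full Zilber--Pink conjecture for $Y\times A$, where $Y$ is $Y(1)$ or any other special curve in $\cA_g$.

Here is an illustration in the spirit of \cite{HJM}. On a fixed elliptic curve over $\IQbar$ in Weierstrass form take three points with abscissas
$$u,\quad u+t,\quad u+2t .$$
They are generically independent, as each is ramified along a line in the $(t,u)$-plane where the other two are not. The pairs $(t,u)$ at which they satisfy two independent relations are Zariski dense; just make two of the points torsion. But by Theorem \ref{thm:points} those pairs for which in addition $y^2=x(x-1)(x-t)$ has complex multiplication lie on finitely many curves.

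As the example shows, the linear relations need not be unlikely by themselves, so \cite{OAI} does not apply to the total space. It does apply to each fibre, but this gives no information as $s$ varies. Moreover we know no bound for the size of the relations in terms of the degree of the point. So the usual form of the strategy of Pila and Zannier \cite{PZ} is not available.

Our proof never estimates the relations. It uses only that they are shared by all Galois conjugates of $(s,x)$. We fix a prime $p$. If the local degree of $s$ at $p$ is large, then many conjugates of $s$ are Hecke translates of $s$ of bounded level. Each of them brings more than $w$ new relations but at most $w$ new parameters. This leads to a contradiction with \cite{OAI} in a high power of $A$. If the local degree is bounded, then the $p$-adic logarithm of $A$ places all conjugates of $s$ in one member of a fixed subanalytic family, and there we count their crystalline periods.

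Several of these ideas have a history. Comparing Galois conjugates with Hecke translates goes back to Edixhoven \cite{Edixhoven}. Writing Zilber--Pink as an inequality in an ultrapower, and minimizing the difference of its two sides, is in the manner of Zilber \cite{Zilber}. See also Stoll \cite{Stoll} for the passage from the conjecture for powers to uniform bounds. The $p$-adic counting theorem is due to Cluckers, Comte and Loeser \cite{CCL}, and Chambert-Loir and Loeser \cite{CL} have applied it to $p$-adic uniformizations.

We should be clear about the limits of what is done. The theorems of \cite{OAI} and \cite{Tsimerman} are used and not reproved, and the first is at present a preprint. Our results are not effective. And we do not treat tori, varying abelian varieties in place of $A$, or isogenies of unbounded degree in $Y(1)^n\times A$.

\section{$s$ is special and $x$ lies in a subgroup}\label{sec:points}

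This section contains the main work.

\begin{theorem}\label{thm:points}
Let $S$ be a special subvariety of $\cA_g$ and let $V\subset S\times A$ be an irreducible closed subvariety over $\IQbar$ that dominates $S$. Suppose that the projection of $V$ to $A$ is not contained in a proper algebraic subgroup. Then the set of $(s,x)\in V$ such that $s$ is special and $x$ lies in an algebraic subgroup of codimension greater than $\dim V-\dim S$ is not Zariski dense in $V$.
\end{theorem}

The proof has six parts.

\subsection{Choosing a smallest counterexample}

It is convenient to replace $S$ by a product. We call
$$S=S_1\times\cdots\times S_n\qquad(n\ge0)$$
\emph{admissible} if it has the following two properties.

First, $S_i=\Gamma_i\backslash X_i$ is the identity component of the Shimura variety attached to a $\IQ$-simple adjoint group $G_i$ and a neat compact open subgroup $U_i$ of its finite adelic points. Here $X_i$ is a hermitian symmetric domain and $\Gamma_i=G_i(\IQ)^+\cap U_i$. We write $G,U,X,\Gamma$ for the products and $\pi:X\to S$ for the quotient map.

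Second, there are a connected finite \'etale cover $\tilde S\to S$ and a finite unramified map $\tilde S\to\cA_{g,3}$ induced by an embedding of Shimura data. Here $\cA_{g,3}$ is the fine moduli space with full level $3$.

All this is defined over $\IQbar$. Every special subvariety of $\cA_g$ is the image of such an $\tilde S$. Omitting a factor from an admissible variety leaves an admissible variety, as one sees by fixing a special point in that factor. For a point $s$ of $S$ we write $s^i$ for its $i$th component and $\hat s^i$ for the tuple of the other components.

We fix a non-principal ultrafilter on $\IN$. The words \emph{almost all $\nu$} refer to it, as do limits and boundedness of sequences indexed by $\nu$. Let $K$ be the corresponding ultrapower of $\IQbar$. It is an algebraically closed field containing $\IQbar$. A $K$-point of a variety over $\IQbar$ is represented by a sequence of algebraic points. It lies in a subvariety defined over $\IQbar$ if and only if almost all terms do. For $K$-points $a,b$ we write $\td(a/b)$ for the transcendence degree of $\IQbar(a,b)$ over $\IQbar(b)$, and $\td(a)$ for that of $\IQbar(a)$ over $\IQbar$.

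For an algebraic point $y$ of an abelian variety over $\IQbar$, let $B(y)$ be the identity component of the smallest algebraic subgroup containing $y$. For a $K$-point $y=(y_\nu)$, let $\ell(y)$ be the dimension of the smallest algebraic subgroup containing $y$, and put
$$e(y)=\ell(y)-\lim\dim B(y_\nu).$$
Roughly speaking, $e(y)$ counts the relations on $y_\nu$ that keep changing with $\nu$.

The theorem of \cite{OAI} states that an irreducible subvariety of an abelian variety, both over $\IQbar$, has only finitely many maximal atypical subvarieties. Atypicality is measured as in (\ref{eq:atypical}), inside the smallest torsion coset containing the subvariety. We use the theorem only through the next lemma.

\begin{lemma}\label{lem:schanuel}
Every $K$-point $y$ of an abelian variety over $\IQbar$ satisfies $e(y)\le\td(y)$.
\end{lemma}
\begin{proof}
Let $Z$ be the locus of $y$ over $\IQbar$. It has dimension $\td(y)$, and the smallest torsion coset containing it has dimension $\ell(y)$. If $e(y)>\td(y)$, then $\dim Z+\dim B(y_\nu)<\ell(y)$ for almost all $\nu$. So almost all $y_\nu$ lie in atypical subvarieties of $Z$. These are contained in a proper closed subset of $Z$ defined over $\IQbar$. This subset then contains $y$, which is absurd.
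\end{proof}

By a \emph{counterexample} we mean an admissible $S$, an abelian variety $A$ over $\IQbar$, and a $K$-point $(s,x)=(s_\nu,x_\nu)$ of $S\times A$ such that the $s_\nu$ are special, $s$ is generic in $S$ over $\IQbar$, and
$$e(x)>\td(x/s).$$

Suppose that Theorem \ref{thm:points} fails. The set in question is a union of subvarieties defined over $\IQbar$, and $V$ has only countably many proper closed subsets over $\IQbar$. So the set contains a sequence of algebraic points that eventually leaves each of them. On lifting the first coordinates to $\tilde S$ and projecting to the admissible variety we get a counterexample.

Among all counterexamples we choose one with $\dim A$ minimal and then with $\dim S$ minimal. We fix it for the rest of the section, and from now on $V\subset S\times A$ denotes the locus of $(s,x)$ over $\IQbar$. We put
$$w=\td(x/s),\qquad B_\nu=B(x_\nu).$$
Let $L$ be the algebraic closure of $\IQbar(s)$ in $K$. For an abelian subvariety $C$ of $A$ let $q_C:A\to A/C$ be the quotient map.

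\begin{lemma}\label{lem:minimal}
The following hold.
\begin{enumerate}
\item[(i)] We have $\dim S>0$ and $\ell(x)=\dim A$.
\item[(ii)] If $C\ne0$, then $\td(x/s,q_Cx)<\dim C-\lim\dim(C\cap B_\nu)$.
\item[(iii)] For each $i$ we have $\td(x/\hat s^i)>w$ and $\td(s^i/\hat s^i,x)<\dim S_i$.
\item[(iv)] The locus of $x$ over $L$ has finite stabilizer in $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) the first claim follows from Lemma \ref{lem:schanuel}. If $\ell(x)<\dim A$, then a positive multiple of $x$ lies in a proper abelian subvariety and gives a smaller counterexample.

In (ii) we have $\ell(q_Cx)=\dim A-\dim C$ and $B(q_Cx_\nu)=q_C(B_\nu)$. So the right-hand side equals $e(x)-e(q_Cx)$. Now
$$e(x)>w=\td(q_Cx/s)+\td(x/s,q_Cx),$$
while $e(q_Cx)\le\td(q_Cx/s)$ by the minimality of $\dim A$.

In (iii) the minimality of $\dim S$ gives $\td(x/\hat s^i)\ge e(x)>w$. The second claim follows because the two transcendence degrees add up to $\dim S_i+w$.

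In (iv), if $C\ne0$ stabilized the locus, then we would have $\td(x/s,q_Cx)=\dim C$. This contradicts (ii).
\end{proof}

We fix a number field $k$ over which the $S_i$, the variety $\tilde S$ with its two maps, $A$, $V$, and all endomorphisms of $A$ are defined. We take it to contain the reflex fields, and we use canonical models. Every abelian subvariety of $A$ is defined over $k$.

A sequence $\sigma=(\sigma_\nu)$ in $\Gal(\IQbar/k)$ defines an automorphism of $K$ that maps $\IQbar$ onto itself. We call $(\sigma s,\sigma x)$ a \emph{conjugate} of $(s,x)$. It is again a smallest counterexample, with the same locus $V$, and
\begin{equation}\label{eq:sameB}
B(\sigma_\nu x_\nu)=B_\nu .
\end{equation}

\subsection{Bounding the degree of $x$ over $s$}

The next lemma is where the powers of $A$ come in.

\begin{lemma}\label{lem:rank}
There are $r\ge0$ and $y\in A^r(K)$ with the following property. If $(s',x')$ is a conjugate of $(s,x)$ with $s'\in S(L)$, then $Nx'=\varphi(y)$ for some integer $N\ge1$ and some homomorphism $\varphi:A^r\to A$.
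\end{lemma}
\begin{proof}
Consider the finite tuples $y$ whose entries are second coordinates of conjugates as in the statement, and put
$$\delta(y)=\td(y/s)-e(y).$$
Lemma \ref{lem:schanuel} gives $\delta(y)\ge-\dim S$. So we can choose $y\in A^r(K)$ with $\delta(y)$ minimal.

Let $(s',x')$ be as in the statement. Let $H$ be the smallest algebraic subgroup of $A^r\times A$ containing $(y,x')$, and let $0\times C$ be the identity component of $H\cap(0\times A)$. Then $\ell(y,x')=\ell(y)+\dim C$.

For almost all $\nu$ the group $B(y_\nu,x'_\nu)$ lies in $H$ and maps onto $B(y_\nu)$. By (\ref{eq:sameB}) the kernel lies in $0\times B_\nu$, so it has dimension at most $\dim(C\cap B_\nu)$. Therefore
$$e(y,x')\ge e(y)+\dim C-\lim\dim(C\cap B_\nu).$$

The image of $H$ in $A^r\times A/C$ is finite over $A^r$, so $q_Cx'$ is algebraic over $\IQbar(y)$. As $s'$ is algebraic over $\IQbar(s)$, we get
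$$\td(x'/s,y)\le\td(x'/s',q_Cx')=\td(x/s,q_Cx).$$

If $C\neq0$, then these two inequalities and Lemma \ref{lem:minimal}(ii) give $\delta(y,x')<\delta(y)$, against our choice. So $C=0$ and $H\to A^r$ has finite kernel. Poincar\'e's reducibility theorem now provides $N$ and $\varphi$.
\end{proof}

\begin{lemma}\label{lem:reldeg}
The degrees $[k(s_\nu,x_\nu):k(s_\nu)]$ are bounded.
\end{lemma}
\begin{proof}
Otherwise there are infinitely many conjugates of the form $(s,x')$. Each $x'$ is a generic point over $L$ of a component of the fibre $V_s$. So infinitely many have the same locus $W$ over $L$. By Lemma \ref{lem:rank} they lie in a subgroup of $A(K)$ of finite rank.

The Mordell--Lang theorem \cite{Faltings,Hindry} says that the Zariski closure of a subset of such a group is a finite union of cosets of abelian subvarieties. So $x'+C\subset W$ for one of our $x'$ and some $C\ne0$. The set of $z$ with $z+C\subset W$ is closed and defined over $L$, hence it is all of $W$. This contradicts Lemma \ref{lem:minimal}(iv) for $(s,x')$.
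\end{proof}

\subsection{Bounding the Hecke translates among the conjugates}

We fix a prime $p\ne3$. Boundedness in $G(\IQ_p)$ is understood through the adjoint representation, which makes $G$ a closed subgroup of ${\rm SL}(\Lie G)$.

\begin{lemma}\label{lem:hecke}
Let $\Gamma'$ have finite index in $\Gamma_i$, and let $\gamma_1,\gamma_2,\ldots$ be elements of $G_i(\IQ)^+$ that tend to infinity in $G_i(\IQ_p)$. Then every element of $G_i(\IR)^+$ is the limit of a sequence $a_j\in\Gamma'\gamma_j\Gamma'$.
\end{lemma}
\begin{proof}
The group $G_i$ is $\IQ$-simple and $G_i(\IR)$ is not compact. By the theorem of Eskin and Oh \cite{EO}, the finite sets $\Gamma'\backslash\Gamma'\gamma_j\Gamma'$ become equidistributed in $\Gamma'\backslash G_i(\IR)^+$ provided that their cardinalities $[\Gamma':\Gamma'\cap\gamma_j^{-1}\Gamma'\gamma_j]$ tend to infinity. So it suffices to check that they do.

Suppose not. As $\Gamma'$ is finitely generated, it then has a subgroup $\Gamma''$ of finite index with $\gamma_j\Gamma''\gamma_j^{-1}\subset\Gamma'$ for infinitely many $j$. By Borel's density theorem $\Gamma''$ is Zariski dense in $G_i$. Its closure in $G_i(\IQ_p)$ is a compact Lie group, whose Lie algebra is therefore an ideal. This ideal projects non-trivially to every simple factor, since $\Gamma''$ has infinite image there. So the closure is open.

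Hence these $\gamma_j$ conjugate a fixed open subgroup into a fixed compact subgroup. On taking logarithms we see that ${\rm Ad}\,\gamma_j$ maps a fixed lattice of the Lie algebra into a bounded set. This contradicts the hypothesis.
\end{proof}

For $\gamma\in G(\IQ)^+$ let $Z_\gamma\subset S\times S$ be the Hecke correspondence formed by the points $(\pi(\tau),\pi(\gamma\tau))$. It is defined over $\IQbar$ and is a product of correspondences on the $S_i$.

\begin{lemma}\label{lem:translates}
The set of $\gamma\in G(\IQ)^+$ such that $(s,s')\in Z_\gamma$ for some conjugate $(s',x')$ of $(s,x)$ is bounded in $G(\IQ_p)$.
\end{lemma}
\begin{proof}
Suppose not. After renumbering the factors we have automorphisms $\sigma_1,\sigma_2,\ldots$ of $K$ as above and $\gamma_j\in G(\IQ)^+$, with $(s,\sigma_js)\in Z_{\gamma_j}$, such that the first components $\gamma_j^1$ tend to infinity in $G_1(\IQ_p)$.

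We start by extracting from $V$ a non-zero covector on $S_1$. Choose dense affine open sets $S_i^\circ\subset S_i$ and \'etale coordinates $f_{i1},f_{i2},\ldots$ on them, all over $k$. Let $\Omega_i$ be the $K$-span of the $df_{il}(s^i)$ in $\Omega_{K/\IQbar}$. Let $\omega_1,\ldots,\omega_h$ be a basis over $k$ of the invariant differentials of $A$, and write $\omega_a(x)\in\Omega_{K/\IQbar}$ for their pull-backs by $x$.

The differentials of $\IQbar(s,x)$ span a space of dimension $\dim S+w$. After renumbering, a basis consists of all the $df_{il}(s^i)$ together with $\omega_1(x),\ldots,\omega_w(x)$. So
\begin{equation}\label{eq:gauss}
\omega_a(x)=\sum_{b=1}^wc_{ab}\,\omega_b(x)+\beta_{a1}+\cdots+\beta_{an}\qquad(w<a\le h)
\end{equation}
with $\beta_{ai}\in\Omega_i$ and all coefficients in $\IQbar(s,x)$. If all $\beta_{a1}$ vanished we would have $\td(x/\hat s^1)\le w$, against Lemma \ref{lem:minimal}(iii). We fix a non-zero one and, abbreviating $f_{1l}$ to $f_l$, write it as
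$$\beta=\sum_lb_l\,df_l(s^1).$$

The tuple $c=(c_{ab})$ describes the tangent space at $x$ of the locus of $x$ over $L$. In other words it is the value of the Gauss map. In characteristic zero the Gauss map of a subvariety with finite stabilizer is generically finite \cite{GH,Abramovich}. So by Lemma \ref{lem:minimal}(iv) the point $x$ is algebraic over $k(s,c)$, and hence so is each $b_l$. We choose polynomials $P_l$ over $k$, in the affine coordinates of $\prod S_i^\circ$ and further variables, such that
$$P_l(s,c,T)\ne0\ \text{ in }K[T],\qquad P_l(s,c,b_l)=0 .$$

Now let $y$ be as in Lemma \ref{lem:rank} and put $L_1=\IQbar(s,y)$. Since $\sigma_js^i$ is algebraic over $\IQbar(s^i)$, we have $\sigma_j\Omega_i=\Omega_i$, and Lemma \ref{lem:rank} applies to $\sigma_jx$. It shows that every $\omega_a(\sigma_jx)$ lies in $\Omega_{L_1/\IQbar}$. So $\sigma_j$ turns (\ref{eq:gauss}) into an expression for an element of $\Omega_{L_1/\IQbar}$ in terms of linearly independent elements of the same space. Its coefficients must lie in $L_1$. Thus
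$$\sigma_jc_{ab}\in L_1,\qquad\sigma_j\beta=\sum_l\xi_{jl}\,df_l(s^1)\quad\text{with }\xi_{jl}\in L_1 .$$
The point is that $L_1$ is finitely generated over $\IQbar$ and does not depend on $j$.

We embed the algebraic closure of $L_1$ in $\IC$ over $\IQbar$ and write $s=\pi(\tau)$. After changing $\gamma_j$ within $\Gamma\gamma_j\Gamma$, which is harmless, we have $\sigma_js=\pi(\gamma_j\tau)$. For a covector $\eta$ at a point of $X_1$ above $S_1^\circ$, write $\eta_l$ for its coordinates in the basis $df_l$. Let $\xi_j\neq0$ be the covector at $\tau^1$ with coordinates $\xi_{jl}$. By the chain rule $\sigma_jb_l=(\gamma_j^1\xi_j)_l$. Put
$$R_{jl}(u,T)=P_l(u,\sigma_j\hat s^1,\sigma_jc,T)\qquad(u\in S_1^\circ).$$
These are non-zero polynomials in $T$ of bounded degree. Their coefficients lie in a fixed finite-dimensional space of regular functions on $S_1^\circ$. Writing $\pi$ also for $X_1\to S_1$, we have
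\begin{equation}\label{eq:R}
R_{jl}\bigl(\pi(a\tau^1),(a\xi_j)_l\bigr)=0
\end{equation}
for $a=\gamma_j^1$.

We claim that (\ref{eq:R}) holds for all $a\in\Gamma'\gamma_j^1\Gamma'$, where $\Gamma'$ has finite index in $\Gamma_1$ and is independent of $j$. For a normal congruence subgroup $\Delta$ of $\Gamma$ let $\pi_\Delta:X\to\Delta\backslash X$ be the quotient map. Since $s$ is generic, $\IQbar(\pi_\Delta(\tau))$ is Galois over $\IQbar(s)$ with group $\Gamma/\Delta$. The union of these fields meets $L_1$ in a finite extension of $\IQbar(s)$, which lies in the field of some $\Delta_0$. Put $\Gamma'=\Delta_0\cap\Gamma_1$.

Then each $\delta\in\Gamma'$ gives an automorphism over $L_1$ of the algebraic closure of $L_1$ that sends every $\pi_\Delta(\tau)$ to $\pi_\Delta(\delta\tau)$. It fixes $\sigma_j\hat s^1$, $\sigma_jc$ and the $\xi_{jl}$. The point $\pi(\gamma_j^1\tau^1)$ and the Jacobian matrix of $\gamma_j^1$ in the coordinates $f_l$ are values at $\pi_\Delta(\tau)$ of rational maps over $\IQbar$, for suitable $\Delta$. So the automorphism carries (\ref{eq:R}) for $a=\gamma_j^1$ into (\ref{eq:R}) for $a=\gamma_j^1\delta$. Multiplying $a$ on the left by an element of $\Gamma'$ changes nothing. This proves the claim.

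Finally we let $j\to\infty$. After rescaling $T$ we may suppose that $\xi_j$ has norm $1$, and we may also normalize $R_{jl}$ to have norm $1$. On a subsequence they converge to $\xi\ne0$ and $R_l\ne0$. By Lemma \ref{lem:hecke}
$$R_l\bigl(\pi(a\tau^1),(a\xi)_l\bigr)=0$$
for all $l$ and all $a\in G_1(\IR)^+$ with $\pi(a\tau^1)\in S_1^\circ$.

Choose such an $a$ for which none of the polynomials $R_l(\pi(a\tau^1),T)$ is zero, and choose $l$ with $(a\xi)_l\ne0$. As $X_1$ is hermitian, the stabilizer of $\tau^1$ contains a circle acting on covectors by all scalars of modulus $1$. Multiplying $a$ on the right by its elements, we find infinitely many roots of $R_l(\pi(a\tau^1),T)$. This is a contradiction.
\end{proof}

\subsection{Bounding the local degree}

We fix an isomorphism $\IQbar_p\cong\IC$ and with it an embedding $\IQbar\subset\IQbar_p$. We recall that $\IQ_p$ has only finitely many extensions of each degree.

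\begin{lemma}\label{lem:local}
There is a finite extension of $\IQ_p$ over which, for almost all $\nu$, all conjugates of $(s_\nu,x_\nu)$ under $\Gal(\IQbar/k)$ are rational.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:reldeg} it suffices to bound the degrees over $\IQ_p$ of the conjugates of $s_\nu$. Replacing $(s,x)$ by a conjugate, we may suppose that $s_\nu$ itself has the largest such degree.

Write $s_\nu=[\tau_\nu,1]$ in adelic notation. Let $T_\nu\subset G$ be the Mumford--Tate torus of $\tau_\nu$ and let $\mu_\nu$ be its Hodge cocharacter. The splitting field of $T_\nu$ has bounded degree. So there is a finite Galois extension $F$ of $\IQ_p$ containing $k$ and all these fields. For $a\in F^\times$ put
$$r_\nu(a)=N_{F/\IQ_p}\bigl(\mu_\nu(a)\bigr)\in T_\nu(\IQ_p).$$
By the reciprocity law that defines canonical models \cite[2.2]{Deligne}, the orbit of $s_\nu$ under $\Gal(\IQbar_p/F)$ is
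\begin{equation}\label{eq:orbit}
\{[\tau_\nu,r_\nu(a)]:a\in F^\times\}.
\end{equation}

We first show that the set $\Lambda\subset G(\IQ_p)$ of all limits $\lim r_\nu(a_\nu)$, with $a_\nu\in F^\times$, is bounded. Let $\lambda$ be such a limit. For almost all $\nu$ we have $r_\nu(a_\nu)\in\lambda U$, and so $[\tau_\nu,\lambda]$ is conjugate to $s_\nu$ over $k$. In particular it lies in $S$. This means that $\lambda\in\gamma^{-1}U$ for some $\gamma\in G(\IQ)^+$, and then $[\tau_\nu,\lambda]=\pi(\gamma\tau_\nu)$. Thus $\gamma$ belongs to the bounded set of Lemma \ref{lem:translates}, and our assertion follows.

We now regard $r_\nu$ as a representation on $\Lie G\otimes F$. The weights of $\mu_\nu$ there are $0$ and $\pm1$. So
$$r_\nu(a)=\sum_\chi\chi(a)\,\epsilon_{\nu\chi}$$
with orthogonal idempotents $\epsilon_{\nu\chi}$. Here $\chi$ runs through the fixed finite set of characters $a\mapsto\prod_\iota\iota(a)^{m_\iota}$, with $\iota\in\Gal(F/\IQ_p)$ and $m_\iota\in\{0,\pm1\}$. Let $dr_\nu=\sum d\chi\cdot\epsilon_{\nu\chi}$ be the differential. It is a $\IQ_p$-linear map on $F$.

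Suppose that the $dr_\nu$ are unbounded. Then there are $b_\nu\in F$ tending to $0$ such that $dr_\nu(b_\nu)$ tends to some $N\ne0$. The eigenvalues $d\chi(b_\nu)$ tend to $0$, so $N$ is nilpotent. For $u\in\IQ_p$ we have
$$\lim r_\nu(\exp(ub_\nu))=\lim\exp(u\,dr_\nu(b_\nu))=\exp(uN).$$
The second series converges uniformly in $\nu$ because a fixed power of $dr_\nu(b_\nu)$ tends to $0$. So $\Lambda$ contains the unbounded group $\exp(\IQ_pN)$, which is impossible.

Hence the $dr_\nu$ are bounded. Choose $b\in F$ at which the $d\chi$ take distinct values. The $\epsilon_{\nu\chi}$ are fixed polynomials in $dr_\nu(b)$, so they converge to idempotents $\epsilon_\chi$. Then $\Lambda$ contains $\sum\chi(p)^m\epsilon_\chi$ for every $m\in\IZ$. As $\chi(p)$ is a power of $p$, we must have $\chi(p)=1$ whenever $\epsilon_\chi\ne0$.

Non-zero idempotents cannot tend to $0$. It follows that $r_\nu(p)=1$ for almost all $\nu$. Since $F^\times/p^\IZ$ is compact and the $\epsilon_{\nu\chi}$ are bounded, almost all groups $r_\nu(F^\times)$ lie in one compact subset of $G(\IQ_p)$. This is covered by finitely many cosets of $U\cap G(\IQ_p)$. So the orbits (\ref{eq:orbit}) have bounded cardinality, as required.
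\end{proof}

\subsection{Excluding weakly special subvarieties}

The weakly special subvarieties of $S\times A$ are the products $M\times(z+C)$, with $M$ weakly special in $S$ and $z+C$ a coset of an abelian subvariety. Let $Z\subset V$ be irreducible over $\IC$ and let $M\times(z+C)$ be the smallest weakly special subvariety containing it. The \emph{weak defect} of $Z$ is $\dim M+\dim C-\dim Z$. One calls $Z$ \emph{weakly optimal} if every strictly larger irreducible subvariety of $V$ has strictly larger weak defect. Every $Z$ lies in a weakly optimal subvariety whose weak defect is no larger.

We regard $A$ as a fibre of a universal abelian variety. Then $S\times A$ lies in a mixed Shimura variety of Kuga type. In this setting Gao \cite[Theorem 8.2]{Gao} proved the following. There are finitely many pairs, each made of a mixed Shimura subdatum and a normal subgroup of its group, such that the weakly special closure of any weakly optimal $Z\subset V$ is the image of an orbit of one of these normal subgroups in its subdatum.

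We apply this inside the smallest subdatum whose image contains $V$. We remove from $V$ the images of the proper subdata that occur; they are defined over $\IQbar$. In the remaining pairs the group maps onto $G$, because $V$ dominates $S$. So the normal subgroup maps onto a product of some of the $G_i$. Its unipotent radical determines the degree of $C$, and $A$ has only finitely many abelian subvarieties of given degree.

We obtain a dense open $V^\circ\subset V$ over $\IQbar$ and a finite set $\mathcal C$ of abelian subvarieties with the following property.
\begin{quote}
$(*)$ If $Z$ is weakly optimal and meets $V^\circ$, then $C\in\mathcal C$ and $M$ is a fibre of the projection of $S$ to a product of some of its factors.
\end{quote}
We shrink $V^\circ$ so that it is defined over $k$ and so that all non-empty fibres of the maps
$$V^\circ\to S\times A/C\quad(C\in\mathcal C),\qquad V^\circ\to\prod_{j\ne i}S_j\times A\quad(1\le i\le n)$$
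have the generic dimension.

\begin{lemma}\label{lem:weakly}
The following holds for almost all $\nu$. If $M\subset S$ is weakly special of positive dimension and $z\in A(\IC)$, then $V^\circ\cap(M\times(z+B_\nu))$ does not dominate $M$.
\end{lemma}
\begin{proof}
Take $\nu$ such that $\dim(C\cap B_\nu)$ has its limiting value for every $C\in\mathcal C$. Suppose that some component of the intersection dominates $M$, and let $Z$ be its closure. The weakly special closure of $Z$ is the product of $M$ and a coset of some $C_0\subset B_\nu$. As $\dim Z\ge\dim M$, the weak defect is at most $\dim C_0$.

Choose a weakly optimal $Z'\supset Z$ with no larger weak defect, and let $M'\times(z'+C)$ be its weakly special closure. Then $(*)$ applies to $Z'$. As $C_0\subset C\cap B_\nu$ we have
\begin{equation}\label{eq:defect}
\dim Z'\ge\dim M'+\dim C-\dim(C\cap B_\nu).
\end{equation}

Suppose $C\ne0$. The image of $Z'$ in $S\times A/C$ has dimension at most $\dim M'$. By the choice of $V^\circ$ we get $\dim Z'\le\dim M'+\td(x/s,q_Cx)$. Together with (\ref{eq:defect}) this contradicts Lemma \ref{lem:minimal}(ii).

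Suppose $C=0$. Then (\ref{eq:defect}) gives $Z'=M'\times\{z'\}$. As $M'\supset M$ has positive dimension, it has some $S_i$ as a factor. So $V^\circ\to\prod_{j\ne i}S_j\times A$ has a fibre of dimension $\dim S_i$. This contradicts Lemma \ref{lem:minimal}(iii).
\end{proof}

\subsection{Counting $p$-adic periods}

By Lemma \ref{lem:local} we can fix a finite extension $F$ of $\IQ_p$, containing $k$, with the following property. For almost all $\nu$ the conjugates of $(s_\nu,x_\nu)$ over $k$ and all their lifts to $\tilde S\times A$ are rational over $F$.

For $u\in\tilde S$ let $\mathbb A_u$ be the corresponding principally polarized abelian variety. The $u\in\tilde S(F)$ whose image in $\cA_{g,3}$ is integral form a compact open set. It contains all special points of $\tilde S(F)$, because complex multiplication implies potentially good reduction. We cover it by finitely many small compact open polydiscs $D$. On each $D$ the polarized reduction $\overline{\mathbb A}$ of $\mathbb A_u$ is independent of $u$.

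Let $H$ be the first crystalline cohomology of $\overline{\mathbb A}$, tensored with $F$. For $u\in D$ there is an isomorphism $H^1_{\rm dR}(\mathbb A_u/F)\cong H$. It is compatible with reduction of endomorphisms, and it is horizontal for the Gauss--Manin connection as $u$ varies \cite{BO,Ogus}. So the Hodge filtration defines an analytic map $\Phi$ from $D$ to the Grassmannian of $g$-planes in $H$. It is an immersion, by the Kodaira--Spencer isomorphism and because $\tilde S\to\cA_{g,3}$ is unramified.

The $\IQ$-algebra $\End(\overline{\mathbb A})\otimes\IQ$ is semisimple. So over a finite Galois extension $F_1$ of $\IQ_p$ containing $F$, the space $H$ has a basis in which $\End(\overline{\mathbb A})$ acts by matrices with algebraic entries. We fix such a basis. After subdividing the polydiscs we may suppose that $\Phi$ embeds $D$ in a standard affine chart $F_1^{g^2}$ of the Grassmannian. We identify this chart with some $\IQ_p^m$ by means of a basis of $F_1$ over $\IQ_p$ that consists of algebraic numbers.

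Heights below are absolute multiplicative heights, and $c,\kappa$ denote positive constants that do not depend on $u$ or $\nu$.

We need the following combination of Tsimerman's lower bound for Galois orbits \cite[\S5]{Tsimerman} with the height bound of Pila and Tsimerman \cite[Theorem 3.1]{PT13}. A special point of $\cA_g$ of degree $d$ over $\IQ$ has a period matrix whose entries are algebraic, of degree bounded in terms of $g$, and of height at most $cd^\kappa$. In particular there are only finitely many special points of bounded degree.

\begin{lemma}\label{lem:height}
If $u\in D$ is special, then the coordinates of $\Phi(u)\in\IQ_p^m$ are algebraic numbers of bounded degree and of height at most $c[k(u):k]^\kappa$.
\end{lemma}
\begin{proof}
Call a quantity \emph{small} if it has a bound of this shape. We identify $\End(\mathbb A_u)$ with a ring of $2g\times2g$ integer matrices by means of a period matrix as above. It is cut out by linear equations whose coefficients have bounded degree and small height. So $\End(\mathbb A_u)\otimes\IQ$ has a basis of integer matrices with small entries.

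By complex multiplication some element of this algebra has $2g$ distinct eigenvalues. The discriminant of the characteristic polynomial is thus a non-zero polynomial of bounded degree on the algebra. Hence some combination $\alpha$ of our basis, with bounded integer coefficients, has distinct eigenvalues. The Rosati involution $\dagger$ is the adjoint for the standard symplectic form. So ${\rm Tr}(\alpha\alpha^\dagger)$ is small.

Since the points of order $3$ are rational, $\alpha$ is defined over $F$ \cite{Silverberg}. Reduction preserves ${\rm Tr}(\alpha\alpha^\dagger)$, and this is a positive definite quadratic form on the fixed lattice $\End(\overline{\mathbb A})$. So the reduction of $\alpha$ acts on $H$ by a matrix of small height over a fixed number field.

The Hodge filtration is stable under this matrix, and so it is spanned by $g$ of its $2g$ eigenlines. Therefore its coordinates in $F_1^{g^2}$ have bounded degree and small height. The coordinates over $\IQ_p$ are fixed linear combinations, with algebraic coefficients, of their conjugates under $\Gal(F_1/\IQ_p)$. The lemma follows.
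\end{proof}

The last ingredient is the counting theorem of Cluckers, Comte and Loeser \cite[\S4.2]{CCL}. A \emph{block} in $\IQ_p^m$ is either a point, or a smooth subanalytic set of pure positive dimension that is contained in a smooth semialgebraic set of the same pure dimension. Suppose we are given a subanalytic family of subsets of $\IQ_p^m$, a bound for the degree, and $\varepsilon>0$. The theorem provides $c(\varepsilon)$ with the following property. In every member of the family and for every $T\ge1$, the points with algebraic coordinates within the degree bound and of height at most $T$ are covered by at most $c(\varepsilon)T^\varepsilon$ blocks contained in that member.

\begin{proof}[Proof of Theorem \ref{thm:points}]
We must derive a contradiction from our counterexample. Let $\tilde V^\circ$ be the preimage of $V^\circ$ in $\tilde S\times A$. Let $\log:A(F)\to\Lie A\otimes F$ be the $p$-adic logarithm, a locally analytic homomorphism on a compact group. For a polydisc $D$ and an $F$-subspace $\mathfrak b$ of $\Lie A\otimes F$ put
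$$E_{D,\mathfrak b}=\{\Phi(u):u\in D,\text{ and }(u,x')\in\tilde V^\circ\text{ for some }x'\in A(F)\text{ with }\log x'\in\mathfrak b\}.$$
As $\mathfrak b$ varies these sets form a subanalytic family. This is why the size of $B_\nu$ plays no role.

Put $d_\nu=[k(s_\nu):k]$. It tends to infinity because $s$ is generic and $\dim S>0$. For almost all $\nu$ every conjugate of $(s_\nu,x_\nu)$ over $k$ lies in $V^\circ(F)$. By (\ref{eq:sameB}) the logarithm of its second coordinate lies in $\mathfrak b_\nu=\Lie B_\nu\otimes F$.

By the box principle and Lemma \ref{lem:height}, some $E_{D,\mathfrak b_\nu}$ contains at least $d_\nu/c$ points of bounded degree and of height at most $cd_\nu^\kappa$. We apply the counting theorem with $\varepsilon=1/(2\kappa)$. For almost all $\nu$ there are more points than blocks, so $E_{D,\mathfrak b_\nu}$ contains a block of positive dimension. We fix such a $\nu$ for which Lemma \ref{lem:weakly} also holds.

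Locally the block is open in a smooth semialgebraic set, so it contains an analytic arc lying on an algebraic curve. We pull the arc back by $\Phi$ and shrink it. This gives a non-constant map $u:\IZ_p\to D$, defined by power series over $F$ that converge on the closed unit disc, such that $\Phi\circ u$ takes its values in $E_{D,\mathfrak b_\nu}$ and in an algebraic curve $Q$ of the Grassmannian. Let $M$ be the Zariski closure over $\IQbar_p$ of the image of the arc in $S$. It is irreducible of positive dimension. By Strassmann's theorem every infinite subset of the arc is dense in $M$.

We claim that $M$ is weakly special. Via $\IQbar_p\cong\IC$ the Taylor series of $u$ is a formal arc at a complex point of $\tilde S$. The Taylor series of parallel transport for the Gauss--Manin connection is determined algebraically, so it is the same for the $p$-adic and the complex topology. Hence the formal arc lies in the preimage of $Q$ under the local complex period map. That map is an immersion. So the preimage is the germ of an analytic curve, and the formal arc parametrizes one of its branches.

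Thus $M$ is the Zariski closure of the image of this branch. The compact dual of $X$ is a closed subvariety of the Grassmannian, so the branch lifts to a piece of an algebraic curve in $X$. The Ax--Lindemann theorem \cite{PT14} says that the Zariski closure of the image of such a piece is weakly special. This proves the claim.

Finally, the $x'\in A(F)$ with $\log x'\in\mathfrak b_\nu$ form a compact group in which $B_\nu(F)$ is open. So they lie in finitely many cosets of $B_\nu$. For one such coset $z+B_\nu$, infinitely many points of the arc lie under $V^\circ\cap(M\times(z+B_\nu))$. So this intersection dominates $M$, which contradicts Lemma \ref{lem:weakly}.
\end{proof}

\section{$s$ is special and the intersection is too large}\label{sec:atypical}

We now allow atypical subvarieties of any dimension, and complex coefficients.

\begin{theorem}\label{thm:atypical}
Let $V$ be an irreducible closed subvariety of $\cA_g\times A$ over $\IC$. Consider the atypical components of the intersections $V\cap(\{s\}\times H)$, where $s$ is a special point, $H$ is a torsion coset, and $\{s\}\times H\subset\spc V$. Their union is not Zariski dense in $V$.
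\end{theorem}

The reduction to isolated points by cutting $V$ is familiar from Bombieri, Masser and Zannier \cite{BMZ}. Here we can cut at singular moduli, because Theorem \ref{thm:points} allows a base of any dimension.

\begin{proof}
After translating by a torsion point and replacing $A$ by an abelian subvariety, we may suppose that $\spc V=S\times A$. Assume that the union is dense. Then special points are dense in the projection of $V$ to $\cA_g$. By the Andr\'e--Oort theorem \cite{Tsimerman} the closure of this projection is special. So $V$ dominates $S$.

Put $w=\dim V-\dim S$. We keep a dense collection of atypical components $W$ which all have the same dimension $d$. By (\ref{eq:atypical}) the corresponding cosets satisfy
\begin{equation}\label{eq:codim}
\dim A-\dim H>w-d .
\end{equation}

Choose algebraically independent complex numbers $v=(v_1,\ldots,v_m)$ such that $V$ is defined over the algebraic closure of $\IQ(v)$. Then so is each $W$. Let $\mathcal V$ and $\mathcal W$ be the Zariski closures over $\IQbar$ of $\{v\}\times V$ and $\{v\}\times W$. They are irreducible, of dimensions $m+\dim V$ and $N=m+d$. The union of the $\mathcal W$ is dense in $\mathcal V$.

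Fix coordinates on a dense affine open subset of $\mathcal V$. After passing to a dense subcollection, we may suppose that each $\mathcal W$ meets this subset and that the same $N$ coordinates $f_1,\ldots,f_N$ are algebraically independent on each $\mathcal W$. We view $f=(f_1,\ldots,f_N)$ as a map to $Y(1)^N$. Let $V'$ be the closure of the resulting image of the open subset in $S\times Y(1)^N\times A$.

The closure of the projection of $V'$ to $S\times Y(1)^N$ contains $\{s\}\times Y(1)^N$ for a dense set of $s$. So $V'$ dominates $S\times Y(1)^N$, and
$$\dim V'-\dim(S\times Y(1)^N)\le m+\dim V-\dim S-N=w-d .$$
The projection of $V'$ to $A$ contains that of $V$ in its closure. So it lies in no proper algebraic subgroup.

The points of $\mathcal W$ at which all $f_i$ are singular moduli are dense in $\mathcal W$. Their images are therefore dense in $V'$. They lie over special points of $S\times Y(1)^N$, and by (\ref{eq:codim}) their last coordinates lie in algebraic subgroups of codimension greater than $w-d$. Now $S\times Y(1)^N$ maps finitely onto a special subvariety of $\cA_{g+N}$ by taking products of abelian varieties. So the image of $V'$ in $\cA_{g+N}\times A$ contradicts Theorem \ref{thm:points}.
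\end{proof}

\section{$s$ lies on a modular or Shimura curve}\label{sec:zp}

The only proper special subvarieties of a special curve are points. So in this case we get the whole conjecture.

\begin{theorem}\label{thm:zp}
Let $Y$ be a special curve in $\cA_g$, for example $Y=Y(1)$, and let $A$ be an abelian variety over $\IQbar$. Then every irreducible closed subvariety $V$ of $Y\times A$ over $\IC$ has only finitely many maximal atypical subvarieties.
\end{theorem}
\begin{proof}
We first show that the atypical subvarieties are not dense in $V$. Those that come from special subvarieties $\{s\}\times H$ are covered by Theorem \ref{thm:atypical}.

The others occur only if $\spc V=Y\times H_0$. They are components $W$ of intersections $V\cap(Y\times H)$ with
$$\dim W>\dim V+\dim H-\dim H_0 .$$
Let $Z$ be the closure of the projection of $V$ to $A$. The smallest torsion coset containing $Z$ is $H_0$. On a dense open subset of $V$ the fibres of $V\to Z$ have dimension $\dim V-\dim Z$. If $W$ meets this subset, then its image in $Z\cap H$ has dimension greater than $\dim Z+\dim H-\dim H_0$. So the image lies in an atypical subvariety of $Z$. These are not dense in $Z$, by Theorem \ref{thm:atypical} applied to the product of a special point and $Z$. This proves our first assertion, for every $V$.

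Write $\delta(Z)=\dim\spc Z-\dim Z$ for an irreducible $Z\subset Y\times A$. Let $V_1$ be a component of the Zariski closure of the union of the atypical subvarieties of $V$. Those that lie in $V_1$ are dense in $V_1$. Each such $W$ satisfies $\delta(W)<\delta(V)$ and is a component of $V_1\cap\spc W$. If $\delta(V_1)\ge\delta(V)$, then all of them would be atypical for $V_1$, against the first assertion.

So $\delta(V_1)<\delta(V)$. A component of $V\cap\spc{V_1}$ that contains $V_1$ is then atypical for $V$, and therefore it equals $V_1$. Hence the maximal atypical subvarieties of $V$ are exactly the finitely many components $V_1$.
\end{proof}

\end{document}
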